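\documentclass[reqno,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\operatorname{id}}

\title[The boundary of chaos: $\mathcal C^2$ mappings and flat points]{The boundary of chaos for $\mathcal C^2$ mappings and for mappings with flat critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is conjectured that a smooth interval mapping whose periods are exactly the powers of two can be approximated both by mappings with positive entropy and by mappings with finitely many periods. We prove this for all multimodal mappings in the $\mathcal C^2$ topology, with no condition on the critical points. In the $\mathcal C^k$ topology, $3\le k\le\infty$, we extend a theorem of Clark and Trejo to mappings with flat critical points, under a mild condition on their shape.
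\end{abstract}

\maketitle

\section{Introduction}

Let $I=[-1,1]$. A mapping $f\colon I\to I$ is \emph{multimodal} if it is continuous, strictly monotone between finitely many turning points, and satisfies $f(\partial I)\subset\partial I$. As in \cite{CT}, $\mathcal C^k(I)$ is the space of multimodal mappings of class $\mathcal C^k$. A mapping has \emph{type $2^\infty$} if its set of periods is $\{2^n:n\ge0\}$. Our subject is the following problem, which is Conjecture I of \cite{CT}; see also \cite{BH,HT}.

\medskip
\noindent\textbf{Boundary of Chaos Conjecture.}
\emph{For $k=0,1,\dots,\infty,\omega$, every $f\in\mathcal C^k(I)$ of type $2^\infty$ is a limit of mappings with positive topological entropy, and a limit of mappings with finitely many periods.}
\medskip

For $k\ge1$ both of these properties are open, so the conjecture says that type $2^\infty$ is exactly their common boundary. The case $k=0$ was settled in \cite{Kl,JS}, and the case $k=1$ by Jim\'enez L\'opez \cite{J}. Hu and Tresser \cite{HT} proved the combinatorial version, for stunted sawtooth mappings.

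\subsection{Main results}
Our first result settles the case $k=2$.

\begin{thmx}\label{A}
Let $f\in\mathcal C^2(I)$ have type $2^\infty$. Then every neighbourhood of $f$ in $\mathcal C^2(I)$ contains a mapping with positive entropy and a mapping with finitely many periods.
\end{thmx}

The critical points of $f$ may be degenerate or infinite in number, and $f$ may have wandering intervals. The theorem cannot be deduced by first smoothing $f$, since smoothing need not preserve the type.

Now let $3\le k\le\infty$, and let $c$ be a critical point of $f\in\mathcal C^k(I)$. We call $c$ \emph{flat} if all derivatives of $f$ of orders $1$ to $k$ vanish at $c$. It has \emph{even order} if $f=f(c)\pm\phi^\ell$ near $c$, with $\ell$ an even integer and $\phi$ a $\mathcal C^k$ diffeomorphism vanishing at $c$. We call $c$ \emph{tame} if at least one of the following holds:
\begin{itemize}
\item the Schwarzian derivative $Sf=f'''/f'-\frac32(f''/f')^2$ is bounded above near $c$;
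\item $f$ is $\mathcal C^\infty$ near $c$, all its derivatives vanish at $c$, and $f$ is convex or concave on a one-sided neighbourhood on each side of $c$.
\end{itemize}
A critical point which is not flat is tame, because $Sf\to-\infty$ there. Critical points modelled on $|x|^\ell$, for real $\ell$, or on $\exp(-|x|^{-\alpha})$ are also tame, whether they are turning points or inflection points.

A mapping of type $2^\infty$ has finitely many \emph{solenoids}. These are nested intersections of cycles of restrictive intervals, see Section~\ref{sec:ren}.

\begin{thmx}\label{B}
Let $3\le k\le\infty$, and let $f\in\mathcal C^k(I)$ have type $2^\infty$ and finitely many critical points, all tame. Suppose that each solenoid either contains a flat critical point, or contains only critical points of even order. Then every neighbourhood of $f$ in $\mathcal C^k(I)$ contains a mapping with positive entropy and a mapping with finitely many periods.
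\end{thmx}

The main point of Theorem~\ref{B} is the second approximation. It is easy to flatten $f$ near a flat point, but doing so moves the orbits of the other turning points, and this can create a horseshoe.

Earlier results for $k\ge2$ rest on renormalization and complex methods. For unimodal mappings they follow from \cite{Su,Ly} in the analytic case and from \cite{Da,dFdMP} in the smooth case. Smania \cite{Sm} treated several quadratic critical points in one solenoid. The closest result is that of Clark and Trejo \cite{CT}, who proved the conjecture for $k\ge3$ and $k=\omega$ when all critical points have even order and there are finitely many parabolic cycles. They proposed the extension to $\mathcal C^2$ mappings with critical points of integer order, and noted that flat points and non-integer orders are beyond their method. In $\mathcal C^2$, period doubling renormalization is not hyperbolic even for unimodal mappings with a non-degenerate critical point \cite{CMMT}, and the a priori bounds of that paper require extra smoothness.

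We do not settle the whole conjecture for $k\ge3$, where we need the hypotheses of Theorem~\ref{B}. Nor do we treat mappings with infinitely many turning points, which the formulation in \cite{HT} allows.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects known results and gives a local form of the theorem of Clark and Trejo. Section~\ref{sec:ren} describes the solenoids.

In Section~\ref{sec:bounds} we use the folding of $f$ to find restrictive intervals with free space around them. This needs no distortion estimate. We pull such a configuration back, and give a step $U\to V$ the weight $|U|^k/|V|$. The weight measures how far a $\mathcal C^k$-small perturbation on $U$ can move points, relative to $V$. The key estimate, Proposition~\ref{prop:bounds}, says that the geometry stays bounded until the total weight reaches $A$, \emph{with constants independent of $A$}.

Section~\ref{sec:boundary} uses the resulting alternative. If the total weight is unbounded, many small perturbations add up to a large one, which can either end the cascade or create a horseshoe. If it is bounded, the solenoid has no flat point, and for $k=2$ a sequence of renormalizations has an analytic limit to which \cite{CT} applies.

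Spreading a perturbation along an orbit goes back to Pugh \cite{Pu}. An alternative between local perturbation and bounded geometry underlies Shen's proof of the $\mathcal C^2$ density of Axiom A \cite{Sh}. Analytic limits of smooth renormalizations are due to Sullivan \cite{Su}, and our use of cross-ratios adapts the Koebe principle of \cite[Chapter IV]{dMvS}.

\subsection{Standing assumptions}
From Section~\ref{sec:ren} on, $k\ge2$ is finite and $f\in\mathcal C^k(I)$ has type $2^\infty$. If $k\ge3$, we assume that $f$ has finitely many critical points, all tame.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
The \emph{$\tau$-scaled neighbourhood} of an interval $M$ is the open interval obtained by adding a piece of length $\tau|M|$ on each side. A mapping has \emph{finite type} if it has finitely many periods. A \emph{horseshoe} is a pair of compact non-degenerate intervals with disjoint interiors, each of which is mapped over both by the same iterate.

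\subsection{Background in dynamics}
We use the following four results.

\begin{thm}[\cite{BF,Mi,BH}; see {\cite[Section 3]{CT}}]\label{thm:open}
A continuous self-mapping of a compact interval has positive entropy if and only if it has a period which is not a power of two. This is the case if it has a horseshoe. Among $\mathcal C^1$ self-mappings, positive entropy and finite type are open conditions. Hence type $2^\infty$ is a closed condition.
\end{thm}

\begin{thm}[{\cite[Theorem III.4.2, Proposition III.4.2]{dMvS}}]\label{thm:structure}
Let $f$ be multimodal of type $2^\infty$. There are non-empty sets $K_0\supset K_1\supset\cdots$ such that $K_n$ is a finite union of compact intervals with disjoint interiors. These intervals form cycles of period $2^n$, and each cycle contains a turning point. For each $n$, the periodic orbits not contained in $K_n$ have bounded periods.
\end{thm}

\begin{thm}[{\cite{MMS}, \cite[Theorem IV.B]{dMvS}}]\label{thm:MMS}
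If all critical points of a $\mathcal C^3$ interval mapping have even order, then its periodic orbits of sufficiently large period are hyperbolic and repelling.
\end{thm}

\begin{thm}[{\cite[Theorem C]{CT}}]\label{thm:CT}
Let $3\le k<\infty$. Suppose that $f\in\mathcal C^k(I)$ has type $2^\infty$ and finitely many parabolic cycles, and that its critical points are interior and of even order. Then $f$ is a $\mathcal C^k$ limit of mappings with positive entropy, and of mappings of finite type.
\end{thm}

\subsection{Cycles of intervals}
Compact intervals $E^i$, $i\in\Z/2^n$, are \emph{arranged dyadically from level $n_0$} if, for each $n_0\le m\le n$, the convex hulls $E^i_m$ of the sets $\bigcup_{j\equiv i\ (2^m)}E^j$, $i\in\Z/2^m$, are pairwise disjoint.

\begin{lem}\label{lem:gap}
Let the $E^i$ be so arranged, and let $\Omega^i\supset E^i_{n_0}$, $i\in\Z/2^{n_0}$, be disjoint intervals. Let $g$ be multimodal with $g(\Omega^i)\subset\Omega^{i+1}$ and $g(E^i)\subset E^{i+1}$. Suppose that all turning points of $g$ in $\bigcup\Omega^i$ lie in $\bigcup E^i$. Then the period of any periodic orbit in $\bigcup\Omega^i\setminus\bigcup E^i$ divides $2^{n+2}$.
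\end{lem}

\begin{proof}
The extreme values of $g$ on $E^i_m$ are attained in $\bigcup E^j$, so $g(E^i_m)\subset E^{i+1}_m$. Suppose that a periodic orbit lies in the hulls of level $m$ but not in those of level $m+1$. Then it stays in the middle gaps of the $E_m^i$, where $g$ is monotone, so its period divides $2^{m+1}$.

Otherwise the orbit stays in the sets $\Omega^i\setminus E^i_{n_0}$. Each has at most two components. On a component $g$ is monotone, and its image meets at most one component of the next set. So $g^{2^{n_0+1}}$ permutes the points of the orbit in each component monotonically, and the period divides $2^{n_0+2}$.
\end{proof}

\begin{lem}\label{lem:trap}
Let $B$ be a union of disjoint compact intervals $B_i$, $i\in\Z/b$. Let $F$ be continuous near $B$, with $F(B_i)\subset B_{i+1}$, and suppose that some iterate $F^t$ maps a neighbourhood of $B$ into $B$. Then the $B_i$ have arbitrarily small compact interval neighbourhoods $L_i$ with $F(L_i)\subset\inter L_{i+1}$.
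\end{lem}

\begin{proof}
The function $\varphi(x)=\max_{0\le j\le t}2^j\dist(F^j(x),B)$ satisfies $\varphi\circ F\le\varphi/2$ near $B$. Take the components of $\{\varphi\le\varepsilon\}$ containing the $B_i$.
\end{proof}

\begin{prop}\label{prop:local}
Let $3\le k<\infty$, let $L_i$, $i\in\Z/b$, be compact intervals, and let $F_i\colon L_i\to\inter L_{i+1}$ be $\mathcal C^k$ mappings whose critical points are interior and of even order. Suppose that $F_b\circ\dots\circ F_1$ has type $2^\infty$ and finitely many parabolic cycles. Then there are polynomials $G_i$, arbitrarily $\mathcal C^k$-close to the $F_i$, whose composition has finite type on $L_1$. The same is true with positive entropy in place of finite type.
\end{prop}

\begin{proof}
By inserting inclusions between nested intervals as extra factors, we may assume that $b$ is a power of two. Place the $L_i$ affinely in $\inter I$, arranged dyadically from level $0$. Extend $F_i$ to a slightly larger interval $L_i'$, with values in $\inter L_{i+1}$. By adding a quadratic turning point in a component of $L_i'\setminus L_i$ where necessary, we can prescribe the signs of the derivative on $\partial L'_i$. So the $F_i$ extend to a mapping $\hat f\in\mathcal C^k(I)$ which fixes $\pm1$ and has no critical point outside $\bigcup\inter L_i'$.

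By Lemma~\ref{lem:gap}, a periodic orbit of $\hat f$ either lies in $\bigcup L_i$ or has period dividing $4b$. The same holds for all $\mathcal C^1$-close multimodal mappings. Thus $\hat f$ has type $2^\infty$. After a generic perturbation away from $\bigcup L_i'$, the orbits of the second kind are hyperbolic, so Theorem~\ref{thm:CT} applies. Restrict the resulting approximations to the $L_i$, noting that an orbit whose period is not a power of two lies in $\bigcup L_i$. By Theorem~\ref{thm:open} we may replace the restrictions by polynomials.
\end{proof}

\section{Entropy and renormalization}\label{sec:ren}

We need a description of the restrictive intervals which remains valid in the presence of wandering intervals.

\begin{lem}\label{lem:J}
There are finitely many, and at least one, families of open intervals $J^i_n$, for $n$ large and $i\in\Z/2^n$, such that
\[
f(J^i_n)\subset J^{i+1}_n,\qquad f(\partial J^i_n)\subset\partial J^{i+1}_n,\qquad J^i_{n+1}\subset J^i_n .
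\]
The intervals of level $n$ in all the families are pairwise disjoint, and the periodic orbits which avoid them have bounded periods.

Call the two intervals of level $n+1$ in $J^i_n$ \emph{siblings}. Call an endpoint of one of them \emph{inner} if it faces the other, and \emph{outer} if not. Then $f$ maps inner endpoints to inner endpoints.
\end{lem}

\begin{proof}
The number of cycles in $K_n$ is bounded. So there are finitely many infinite nested sequences of cycles $(I^i_n)$, and at least one. For each put $X=\bigcap_n\bigcup_iI^i_n$. A point lies in at most two intervals of $K_n$, so $X$ contains no periodic point, and hence no point with a finite orbit. Points of $\partial I$, and points common to two intervals of $K_n$, have finite orbits. So the convex hulls $X^i_n$ of $X\cap I^i_n$ lie in $\inter I$ and are pairwise disjoint, also between different sequences.

For large $n$ all turning points in $\bigcup_iX^i_n$ belong to $X$, so $f(X^i_n)\subset X^{i+1}_n$. The return mapping $f^{2^n}$ permutes cyclically the four hulls of level $n+2$ in $X^i_n$. Hence each endpoint of $X^i_n$ enters its interior within two returns. The set of points whose orbits enter $\bigcup_iX^i_n$ is therefore open, and it is completely invariant. Let $J^i_n$ be its component containing $X^i_n$. These components are distinct, because the residue $i-t$ defined by $f^t(x)\in X^i_n$ is locally constant in $x$. The displayed inclusions and the disjointness follow.

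An endpoint of $J^i_{n+1}$ is inner exactly when it lies in $X^i_n$, which gives the last assertion. Finally, a periodic orbit of large period lies in $\bigcup_iI^i_{n+2}$ for one of our sequences. It visits the middle two of the four intervals in $I^i_n$, so it meets $X^i_n$.
\end{proof}

The \emph{solenoid} of a family is $S=\bigcap_n\bigcup_i\overline{J^i_n}$. As above, it contains no point with a finite orbit, so it avoids all the endpoints. For a component $Y$ of $S$, let $J_n(Y)$ be the interval of level $n$ containing $Y$, and let $Y'$ be the component containing $f(Y)$.

Fix $n_0$ so large that all turning points in $\bigcup_i\overline{J^i_{n_0}}$ belong to $S$, and those in any one interval belong to a single component. We call $Y$ a \emph{fold} if it contains an odd number of turning points. A fold $Y$ is \emph{two-sided} if $S$ meets both components of $J_n(Y)\setminus Y$ for every $n$.

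\begin{lem}\label{lem:S}
The following hold for $n\ge n_0$.
\begin{enumerate}
\item Every point of $J^i_n\setminus S$ is within $\delta_n$ of $\partial J^i_n$, where $\delta_n\to0$.
\item No turning point is an endpoint of a non-degenerate component of $S$.
\item If $Y$ is a fold, $f$ maps $\partial J_n(Y)$ to the inner endpoint $y_n$ of $J_n(Y')$. It maps each component of $J_n(Y)\setminus\overline{J_{n+1}(Y)}$ homeomorphically onto the interval between $y_n$ and $y_{n+1}$.
\item There is a two-sided fold. In particular $f^{2^n}$ maps $\partial J^i_n$ to the inner endpoint of $J^i_n$, and $\overline{J^i_{n+1}}\subset J^i_n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise there are $\delta>0$ and points $x_m\notin S$, converging to some $x$, whose $\delta$-neighbourhoods lie in intervals of levels tending to infinity. Then $x\in\inter S$, which is absurd.

(2) If such an endpoint were a turning point, a whole neighbourhood of it would be mapped into $S$. But it is a limit of endpoints of the $J_n(Y)$, whose images are not in $S$.

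(3) Suppose that $Y$ contains turning points. Then $f$ is strictly monotone on each component of $J_n(Y)\setminus Y$, and it enters $J_m(Y')$ at the point where this component enters $J_m(Y)$. So it maps the component onto a component of $J_n(Y')\setminus Y'$. The two images coincide exactly when the number of turning points is odd. Now use that inner endpoints go to inner endpoints.

(4) If no fold is two-sided, the previous paragraph shows that for large $n$ the mapping $f$ acts monotonically on the components of $S$ in each $J^i_n$. Then $f^{2^n}$ cannot permute cyclically the four intervals of level $n+2$ in $J^i_n$, a contradiction. For the last inclusion, the endpoints of $J^i_{n+1}$ are eventually mapped into $J^i_n$, and those of $J^i_n$ are not.
\end{proof}

Let $B^i_n$ be the convex hull of $S\cap J^i_n$. As in the proof of Lemma~\ref{lem:J}, we have $f(B^i_n)\subset B^{i+1}_n$, and
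\begin{equation}\label{eq:ends}
\begin{gathered}
\text{within two returns, each endpoint of $B^i_n$ enters one of}\\
\text{the two middle hulls of level $n+2$ in $B^i_n$.}
\end{gathered}
\end{equation}

\section{Real bounds}\label{sec:bounds}

Let $\omega$ be the modulus of continuity of $f^{(k)}$. Let $\Sigma$ be the set of turning points if $k=2$, and the set of all critical points if $k\ge3$. In both cases $\Sigma$ is finite.

\subsection{Estimates for one step}
We use the Landau--Kolmogorov inequality: on an interval of length $\rho$,
\[
\sup|u^{(i)}|\le C_m\big(\rho^{-i}\osc u+\rho^{m-i}\sup|u^{(m)}|\big),\qquad 1\le i\le m.
\]

\begin{lem}\label{lem:cost}
Let $U,V$ be intervals with $f(U)\subset V$, and put $\kappa=|U|^k/|V|$.
\begin{enumerate}
\item If $\kappa\,\omega(|U|)\le1$, then $|f'|\le C_k|V|/|U|$ on $U$.
\item Suppose that $f(\partial U)\subset\partial V$. Let $\psi\colon V\to V$ be smooth and equal to the identity near $\partial V$, with $\|\psi-\id\|_{\mathcal C^k}\le t$ after $V$ is rescaled to unit length. Let $g=\psi\circ f$ on $U$ and $g=f$ elsewhere. Then
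\[
\|g-f\|_{\mathcal C^k}\le C_k\,t\,\big(\kappa^{-1}+\omega(|U|)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\mu=\kappa^{-1}+\omega(|U|)$ and $\rho=(|V|/\mu)^{1/k}\le|U|$. A $k$-th divided difference gives a point of $U$ where $|f^{(k)}|\le C/\kappa$, so $|f^{(k)}|\le C\mu$ on $U$. Hence $|f^{(i)}|\le C|V|\rho^{-i}$ for $1\le i\le k$. In (1) we have $\rho\ge|U|/2$. In (2) the chain rule gives $|(g-f)^{(i)}|\le Ct|V|\rho^{-i}=Ct\mu\rho^{k-i}$ for $0\le i\le k$.
\end{proof}

For points $x,y,z,w$ in monotone order put
\[
[x,y,z,w]=\frac{|z-y|\,|w-x|}{|y-x|\,|w-z|},\qquad
\Delta(w)=\frac{[f(x),f(y),f(z),f(w)]}{[x,y,z,w]}.
\]
In the next lemma it matters that only the weight of the smaller interval appears.

\begin{lem}\label{lem:cross}
There is $C_0=C_0(f)$ such that for all $A,\tau>0$ there is $\delta>0$ with the following property. Let $V\subset W$ be open intervals such that $W\cap\Sigma=\emptyset$ and $f(W)$ contains the $\tau$-scaled neighbourhood of $f(V)$. Suppose that $|V|\le\delta$ and $\kappa:=|V|^k/|f(V)|\le A$. Then, for $x,y,z\in\overline V$ and $w\in\partial W$ in monotone order,
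\[
-\log\Delta(w)\le\kappa/A+C_0|W|.
\]
\end{lem}

\begin{proof}
We may assume that $x<y<z<w$ and that $f$ is increasing on $W$. Write $D_{xy}$ for the difference quotient of $f$, and $u=f[x,y,z]$, $v=f[x,z,w]$ for second divided differences. Then $\Delta(w)=D_{yz}D_{xw}/(D_{xy}D_{zw})$, where
\[
\begin{aligned}
D_{xy}&=D_{xz}-(z-y)u,& D_{yz}&=D_{xz}+(y-x)u,\\
D_{xw}&=D_{xz}+(w-z)v,& D_{zw}&=D_{xz}+(w-x)v.
\end{aligned}
\]
Expanding, we find
\[
D_{yz}D_{xw}-D_{xy}D_{zw}=(z-x)\Big((u-v)\big(D_{xz}+(w-y)v\big)+(w-y)v^2\Big).
\]
The number $D_{xz}+(w-y)v$ lies between $D_{xw}$ and $D_{zw}$. Hence $1-\Delta(w)$ is at most $(z-x)|u-v|\max(\Delta(w)/D_{yz},1/D_{xy})$. Whether or not $\Delta(w)\le1$, this gives
\begin{equation}\label{eq:loss}
\Delta(w)\ge1-\frac{|V|\,\osc(f'',[x,w])}{\inf_Vf'}.
\end{equation}
We also always have
\begin{equation}\label{eq:far}
\frac{w-z}{w-x}\le\frac{D_{xw}}{D_{zw}}\le\frac{f(w)-f(x)}{f(w)-f(z)}.
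\end{equation}
Fix $\sigma>0$. If $w>x+\sigma$, apply \eqref{eq:far} at $w$ and at $x+\sigma$. As $f$ is constant on no interval, we get $\Delta(w)\ge(1-C_\sigma|V|)\Delta(x+\sigma)$. For small $\delta$ the first factor is at least $e^{-|W|}$, because $|W|\ge\sigma$. So we may assume that $w-x\le\sigma$, allowing $w$ to be any point of $\overline W$ beyond $V$.

\emph{The case $k=2$.} Put $d=|f(V)|/|V|\ge|V|/A$. We claim that $f'\ge\theta d$ on $V$, where $\theta=\min(1/4,\sqrt{\tau/2})$. Suppose that $f'(x_0)<\theta d$. Since $f'=d$ somewhere in $V$, we have $|f''|\ge3d/(4|V|)$ somewhere in $V$. For small $\delta$, uniform continuity gives $|f''|\ge d/(2|V|)$ on the $1$-scaled neighbourhood of $V$. So on one side of $x_0$ the derivative decreases, and $W$ must end within distance $2\theta|V|$. The corresponding component of $W\setminus V$ has an image shorter than $2\theta^2|f(V)|\le\tau|f(V)|$, a contradiction.

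Now \eqref{eq:loss} gives $\Delta(w)\ge1-\kappa\,\omega(\sigma)/\theta$. It suffices to choose $\sigma$ with $\omega(\sigma)\le\theta/(2A)$.

\emph{The case $k\ge3$.} Suppose first that $Sf\le2K^2$ on $(x,w)$, where $K=K(f)$, and take $\sigma\le1/K$. Let $\vartheta(t)=\tan K(t-x)$. Then $f\circ\vartheta^{-1}$ has non-positive Schwarzian derivative, so it does not decrease cross-ratios. Hence $\Delta(w)\ge e^{-C(w-x)}$ with $C=C(K)$.

For small $\sigma$, it remains to treat $V$ near a critical point $c$ of the second tame kind. Extend $f'$ by zero across $c$ from the side containing $V$, and put $\rho=|f'|^{1/(4k)}$. On the interval of length $\rho(t)$ running from $t$ towards $c$ we have $|f'|\le|f'(t)|$. The Landau--Kolmogorov inequality for $f'$, with $m=4k$, gives
\[
|f''|\le C|f'|/\rho,\qquad |f'''|\le C|f'|/\rho^2 .
\]
In particular $\rho$ is Lipschitz. At some point of $V$ we have $f'\ge|V|^{k-1}/A\ge|V|^k$, that is, $\rho\ge|V|^{1/4}$. So within distance $|V|^{1/3}$ of $V$ we have $\rho\ge|V|^{1/4}/2$, and $f'$ varies by a factor of at most two.

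If $w-x\le|V|^{1/3}$, then \eqref{eq:loss} gives $\Delta(w)\ge1-C|V|^{1/2}(w-x)$. Otherwise \eqref{eq:far} gives $\Delta(w)\ge(1-C|V|^{3/4})(1-|V|^{2/3})$, and $|W|\ge|V|^{1/3}$. In both cases $-\log\Delta(w)\le|W|$ for small $\delta$.
\end{proof}

\subsection{Free space at a fold}
Fix a solenoid $S$. We call $S$ \emph{thick} if there are $\tau>0$ and a fold consisting of a single point $c$ such that
\begin{equation}\label{eq:thick}
|f(J_n(c))|\ge(1+\tau)|f(J_{n+1}(c))|
\end{equation}
for infinitely many $n$. Otherwise $S$ is \emph{thin}. We now define an infinite set of \emph{admissible} levels $n$. For each of them we choose intervals $Q_1\subset M_1\subset P_1$, with $P_1$ of level $n$ and $Q_1$ of level $n+1$.

If $S$ is thick, the admissible levels are those satisfying \eqref{eq:thick}. We take $P_1=J_n(c)$ and $Q_1=M_1=J_{n+1}(c)$.

If $S$ is thin, take a two-sided fold $Y$ and put $\tau=1$. For each $m$, record on which side of $Y$ the sibling of $J_{m+1}(Y)$ lies. Divide the levels into maximal strings on which this side is constant. The strings are finite, and the numbers $|y_m-y_{m+1}|$ are summable. So there are infinitely many pairs of consecutive strings, starting at levels $n'<n$, with
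\[
|y_{n'}-y_n|\ge|y_n-y_{n+1}|.
\]
These $n$ are admissible. We let $P_1=J_n(Y)$, let $Q_1$ be the sibling of $J_{n+1}(Y)$, and let $M_1$ be the component of $P_1\setminus\overline{J_{n+1}(Y)}$ containing $Q_1$.

In both cases put $q=2^n$, and use the following notation.
\begin{itemize}
\item $Q_j$, $j\in\Z$, are the intervals of level $n+1$, labelled so that $f(Q_j)\subset Q_{j-1}$.
\item $Q'_j=Q_{j+q}$ is the sibling of $Q_j$, and $P_j$ is the interval of level $n$ containing both.
\item $Z_j$ is the closed interval, possibly a point, between $Q_j$ and $Q_j'$. It is mapped homeomorphically onto $Z_{j-1}$.
\item $M_0=f(M_1)$, and $V_0$ is the $\tau$-scaled neighbourhood of $M_0$. Note that $|V_0|\to0$ as $n\to\infty$.
\item For $j\ge1$, $M_j$ and $T_j$ are the components of $f^{-(j-1)}(M_1)$ and $f^{-j}(V_0)$ containing $Q_j$.
\end{itemize}

\begin{lem}\label{lem:free}
For large admissible $n$ and $j\ge1$, the only interval of level $n$ of the family which meets $T_j$ is $P_j$. If $S$ is thick, then $M_j=Q_j$ and $T_j\subset P_j$. If $S$ is thin, then $f$ is monotone on $T_1$.
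\end{lem}

\begin{proof}
In the thick case \eqref{eq:thick} gives $T_1\subset P_1$. The assertions follow because endpoints go to endpoints.

In the thin case, $M_0$ is the interval between $y_n$ and $y_{n+1}$. One component of $T_1\setminus\overline{M_1}$ lies in $J_{n'}(Y)\setminus J_n(Y)$, on the side of $Q_1$. The intervals of level $n$ in this set lie in the siblings of $J_{n'+1}(Y),\dots,J_n(Y)$, which are on the opposite side.

The other component lies in $Q_1'=J_{n+1}(Y)$ and contains no turning point. If $Y$ is a point, this holds because thinness gives $f(Y)\notin V_0$. If not, it holds by Lemma~\ref{lem:S}(2), since $|V_0|\to0$. This proves the lemma for $j=1$, and the general case follows by applying $f^{j-1}$.
\end{proof}

Consequently, a point of $I$ lies in at most four of $T_1,\dots,T_{2q}$.

\subsection{Pulling back}
Call $j\in\{1,\dots,2q\}$ \emph{special} if $T_j\cup P_j$ meets $\Sigma$. The number of special indices is bounded independently of $n$. The index $1$ is special, and so is at least one of any $q$ consecutive indices.

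Define intervals $U_j$ and $V_j\subset W_j$ inductively. Let $U_j\subset T_j$ be the component of $f^{-1}(V_{j-1})$ containing $M_j$.
\begin{itemize}
\item If $j$ is special, put $W_j=U_j$. Obtain $V_j$ from $M_j$ by adding half of each component of $U_j\setminus M_j$.
\item Otherwise put $V_j=U_j$, and let $W_j$ be the component of $f^{-1}(W_{j-1})$ containing $V_j$.
\end{itemize}
The \emph{weight} of step $j$ is
\[
\kappa_j=|U_j|^k/|V_{j-1}|.
\]

If $S$ is thick, put $r=2q$ and $H_j=\bigcap_if^{2qi}(\overline{Q_j})$ for $j\ge1$. The interval $H_j$ contains the inner endpoint of $Q_j$, and meets the closure of every deeper interval in $Q_j$. So $c\in H_1$, and $H_0:=f(H_1)=\overline{M_0}$.

If $S$ is thin, let $r$ be the largest index such that $U_1,\dots,U_r$ contain no turning point, and put $H_j=\overline{M_j}$. For $1\le j\le r$,
\begin{equation}\label{eq:thin}
\begin{gathered}
\text{$M_j$ joins the outer endpoint of $P_j$ to the inner endpoint of $Q'_j$,}\\
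\text{and the component of $U_j\setminus\overline{M_j}$ at the latter point lies in $Q'_j$.}
\end{gathered}
\end{equation}
For $j=1$ this holds because the side changes at level $n$. It passes from $j-1$ to $j$ because $f\colon U_j\to V_{j-1}$ is a homeomorphism, $f(Z_j)=Z_{j-1}$, and $f$ respects interiors, endpoints and inner endpoints. Since $f$ maps $\partial P_{q+1}=\partial P_1$ to an inner endpoint, we get $r\le q$.

In both cases $f(H_j)=H_{j-1}$ for $1\le j\le r$. For $0\le j\le r$, one endpoint $p_j$ of $M_j$ lies in $Z_j$. The component $N_j$ of $V_j\setminus\overline{M_j}$ at $p_j$ satisfies $M_j\cup N_j\subset P_j$.

\begin{prop}\label{prop:bounds}
There are $C\ge1$ and $\varepsilon_n\to0$ with the following property. Let $A>0$, and let $n$ be admissible and sufficiently large in terms of $A$. Suppose that $0\le j\le r$ and $\kappa_1+\dots+\kappa_j\le A$. Then:
\begin{enumerate}
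\item $H_j$ and both components of $V_j\setminus M_j$ have length at least $|V_j|/C$;
\item if $j\ge1$ and $a$ is the largest special index with $a\le j$, then $f^{j-a}\colon V_j\to V_a$ is a diffeomorphism with distortion at most $C$, and both components of $W_j\setminus V_j$ have length at least $|V_j|/C$;
\item $|V_j|\le\varepsilon_n$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear. The constants at step $j$ will depend only on those at step $a-1$, so they are increased a bounded number of times. As $f$ is constant on no interval, (3) at step $j-1$ shows that $|U_j|\le\varepsilon_n'$, where $\varepsilon'_n\to0$.

Let $j$ be special. For large $n$, Lemma~\ref{lem:cost}(1) gives $|f'|\le C_k|V_{j-1}|/|U_j|$ on $U_j$. The image of $H_j$ is $H_{j-1}$. The image of each component of $U_j\setminus M_j$ covers a component of $V_{j-1}\setminus\overline{M_{j-1}}$. So these three intervals have lengths comparable to $|U_j|$, which gives (1) and (2).

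Now let $j$ be non-special, so that $f^{j-a}\colon W_j\to W_a$ is a homeomorphism. Take $x,y,z\in\overline{V_j}$ and $w\in\partial W_j$ in monotone order, and denote their images under $f^{j-a}$ by primes. By induction, Lemma~\ref{lem:cross} applies to each pair $V_i\subset W_i$ with $a<i\le j$. Since $\sum\kappa_i\le A$ and $\sum|W_i|\le4|I|=8$, we get
\[
[x,y,z,w]\le e^{1+8C_0}[x',y',z',w'].
\]
By (2) at step $a$, the ratio $|w'-x'|/|w'-z'|$ is bounded. So, with $C_1$ independent of $A$,
\begin{equation}\label{eq:koebe}
\frac{|z-y|}{|y-x|}\cdot\frac{|w-x|}{|w-z|}\le C_1\frac{|z'-y'|}{|y'-x'|}.
\end{equation}
Drop the second factor on the left, and use both endpoints of $W_j$. This shows that the difference quotients of $f^{j-a}$ on adjacent subintervals of $V_j$ have ratio at most $C_1$. So the distortion is at most $C_1^2$, and (1) follows from (1) at step $a$. Taking $\{x,z\}=\partial V_j$ in \eqref{eq:koebe} now gives $|w-z|\ge|V_j|/C_1^2$, which completes (2).

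Finally, $p_j\notin S$, and by (1) its distance from $\partial P_j$ is at least $|V_j|/C$. Lemma~\ref{lem:S}(1) gives $|V_j|\le C\delta_n$, which is (3).
\end{proof}

\begin{cor}\label{cor:alt}
One of the following holds.
\begin{itemize}
\item[(I)] $\kappa_1+\dots+\kappa_r\to\infty$ along the admissible levels.
\item[(II)] We have $\max_i|J^i_n|\to0$, and $\sum_i|J^i_n|^k/|J^{i+1}_n|$ is bounded along a sequence of levels. Moreover, $S$ contains no point where $f',\dots,f^{(k)}$ all vanish.
\end{itemize}
\end{cor}

\begin{proof}
Suppose that $\kappa_1+\dots+\kappa_r\le A$ for arbitrarily large admissible $n$.

We first show that $S$ is thick. If not, then $U_{r+1}$ contains a turning point $c$. This interval is short and contains $Q_{r+1}$, so $c$ is close both to $S$ and to its complement. There are finitely many turning points, so by Lemma~\ref{lem:S}(2), $\{c\}$ is a component of $S$. By Lemma~\ref{lem:free}, $P_{r+1}=J_n(c)$.

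By Lemma~\ref{lem:S}(3), $f(J_{n+1}(c))$ lies in the sibling nearer to the outer endpoint of $P_r$. By \eqref{eq:thin} this is $Q_r\subset M_r$. Hence $N_r\subset f(J_n(c))\setminus f(J_{n+1}(c))$. Proposition~\ref{prop:bounds}(1) now gives \eqref{eq:thick} with $\tau=1/C$, a contradiction.

So $S$ is thick, and $M_1,\dots,M_{2q}$ are all the intervals of level $n+1$. They have length at most $\varepsilon_n$, and $|Q_j|^k/|Q_{j-1}|\le|Q_j|^k/|f(Q_j)|\le C\kappa_j$. If $f',\dots,f^{(k)}$ vanished at a point of $Q_j$, we would have $|f(Q_j)|\le\omega(\varepsilon_n)|Q_j|^k$. For large $n$ this contradicts $\kappa_j\le A$.
\end{proof}

\section{The boundary of chaos}\label{sec:boundary}

We say that a solenoid $S$ is \emph{unstable} if there are $g^+,g^-\in\mathcal C^k(I)$, arbitrarily close to $f$ and equal to $f$ outside a compact subset of $\bigcup_iJ^i_{n_0}$, such that:
\begin{itemize}
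\item $g^+$ has positive entropy;
\item $g^-(J^i_{n_0})\subset J^{i+1}_{n_0}$, and the periodic orbits of $g^-$ in $\bigcup_iJ^i_{n_0}$ have bounded periods.
\end{itemize}

\subsection{Solenoids with unbounded weight}

\begin{prop}\label{prop:I}
In case \textup{(I)}, $S$ is unstable. If $f$ is $\mathcal C^\infty$, then so are $g^\pm$.
\end{prop}

\begin{proof}
All constants $C$ below are independent of $A$ and $n$. Fix a large $A$, and then a large admissible $n$. Let $j_*\le r$ be the first index with $\kappa_1+\dots+\kappa_{j_*}>A$. Proposition~\ref{prop:bounds} applies to all $j<j_*$.

Cut $\{0,\dots,j_*-1\}$ just before each special index. This gives a bounded number of pieces, so one piece $\{a,\dots,s\}$ satisfies $\sum_{j=a}^s\kappa_{j+1}\ge A/C$. It has at most $q$ elements, and $s=0$ if $a=0$. The mappings $V_s\to V_j$, $a\le j\le s$, have bounded distortion.

The intervals $P_{a+1},\dots,P_{s+1}$ are distinct. Take every second one in their order on the line. By Lemma~\ref{lem:free}, this yields a set $\Lambda\subset\{a,\dots,s\}$ such that the $U_{j+1}$, $j\in\Lambda$, are disjoint and $A':=\sum_{j\in\Lambda}\kappa_{j+1}\ge A/C$.

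\smallskip
\noindent\emph{The perturbation.} Below we choose smooth vector fields $\xi_j$, compactly supported in $V_j$. Their sizes are measured after rescaling $V_j$ to unit length, and their $\mathcal C^{k+1}$ norms are at most $C$. Let $t_*$ be a constant. Put $t_j=t_*\kappa_{j+1}/A'$ for $j\in\Lambda$, and $t_j=0$ otherwise. Let $\psi_j$ be the time $t_j$ flow of $\xi_j$. Set $g=\psi_j\circ f$ on $U_{j+1}$ for $j\in\Lambda$, and $g=f$ elsewhere. By Lemma~\ref{lem:cost}(2),
\[
\|g-f\|_{\mathcal C^k}\le C(t_*)\big(A^{-1}+\omega(\varepsilon'_n)\big),
\]
which is as small as we wish.

The mapping $g$ has the same turning points as $f$. It differs from $f$ only on short intervals meeting $S$, so $g(J^i_{n_0})\subset J^{i+1}_{n_0}$. By Lemma~\ref{lem:free}, only $\psi_j$ affects $g$ on $\overline{P_{j+1}}$. Define an increasing homeomorphism $\pi$ of $V_s$ by
\[
f^{s-a}\circ\pi=\psi_a\circ f\circ\psi_{a+1}\circ\dots\circ f\circ\psi_s .
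\]
It is the composition, for total time $t_*$, of the flows of the $\xi_j$ pulled back to $V_s$. Where $|\xi_j|\ge1$, the pulled back field has size at least $1/C$. So a fixed $t_*$ suffices to carry a point across any interval on which all the fields have the same direction and size at least one.

\smallskip
\noindent\emph{Finitely many periods.} Let $E_j=\overline{Q_j}\cup Z_j\cup\overline{Q'_j}\subset P_j$. Obtain $M^+$ from $M_s$ by adding half of each component of $V_s\setminus M_s$. If $f$ has $b$ turning points, then $f^q$ has at most $2^b$ laps on $P_s$. So we can choose an interval $O\subset M^+$, of length at least $|V_s|/C$ and on which $f^q$ is monotone, in one of the following positions:
\begin{itemize}
\item[(i)] $O\subset Q'_s$;
\item[(ii)] $O\subset Z_s$;
\item[(iii)] $O\subset M_s\cap Q_s$, and $Z_s\cup\overline{Q_s'}\subset M^+$.
\end{itemize}
Indeed, (i) or (ii) is possible if $Z_s\cup\overline{Q_s'}$ covers $N_s\cap M^+$. If it does not, then $S$ is thick and (iii) is possible.

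Let $o$ be the midpoint of $O$. Let $\xi_j$ point towards $f^{s-j}(o)$, with size at least one on $f^{s-j}(M^+\setminus O)$. Then $\pi(M^+)\subset O$. Also $\psi_j$ maps every interval containing $f^{s-j}(o)$ into itself, so $g(E_{j+1})\subset E_j$ for all $j$. By Lemma~\ref{lem:gap}, it is enough to bound the periods of $g^q$ on $E_{s+1}$.

In position (ii), $g^q$ maps $\overline{Q'_{s+1}}$ into $\overline{Q_{s+1}}\cup Z_{s+1}$, and maps the latter set into $Z_{s+1}$. On $Z_{s+1}$ it is monotone, so its periods are at most two.

In position (i) put $E=\overline{Q_{s+1}}\cup Z_{s+1}$, and in position (iii) put $E=E_{s+1}$. Then $f(E)\subset M^+$. So $E\subset U_{s+1}$, and
\[
g^q=f^{q-1}\circ\pi\circ f\quad\text{on }E.
\]
In position (i), $g^q$ maps both $E$ and $\overline{Q'_{s+1}}$ into $\overline{Q_{s+1}}$. So in both positions all periodic points of $g^q$ in $E_{s+1}$ lie in $E$. The mapping $f$ is injective on these points, and conjugates $g^q$ to $f^q\circ\pi$. The latter is monotone on $M^+$, so again the periods are at most two. This gives $g^-$.

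\smallskip
\noindent\emph{Positive entropy, $S$ thin.} Let $\xi_j$ have the direction from $p_j$ into $M_j$, with size at least one on $\overline{M_j}$. Since $s+1\le r$, the mapping $f\colon U_{s+1}\to V_s$ is a homeomorphism. Use it to transport $\pi$ to $U_{s+1}$, and extend by the identity to get $\tilde\pi$. By \eqref{eq:thin}, $\tilde\pi$ fixes the inner endpoint $p$ of $P=P_{s+1}$, and moves $Q_{s+1}$ beyond the outer endpoint.

Choose $x_0\in f^q(Q'_{s+1})\subset Q_{s+1}$. Then $\tilde\pi^{-1}(\overline P)\subset[p,x_0]$. All the $\psi_j$ push in the same direction, so orbits starting in $\tilde\pi^{-1}(\overline P)$ stay in $\bigcup\overline{P_j}$ for $q$ steps. Hence $g^q=f^q\circ\tilde\pi$ there. Since $f^q(\partial P)=\{p\}$, two subintervals of $\overline P$ with disjoint interiors are each mapped by $f^q$ over $[p,x_0]$. Their preimages under $\tilde\pi$ form a horseshoe for $g$.

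\smallskip
\noindent\emph{Positive entropy, $S$ thick.} Suppose that $a\ge1$. Let $\xi_j$ vanish on $N_j$ and point away from $p_j$, with size at least one on $\overline{Q_j}\setminus H_j$. This is possible because $|H_j|\ge|V_j|/C$. Then $\pi(H_s)\supset\overline{Q_s}$, and $g=f$ on $\overline{Q'_{j+1}}$ for $a\le j\le s$. So
\[
g^{2q}=f^{s-a}\circ\pi\circ f^{2q-(s-a)}\quad\text{on }\overline{Q_a}.
\]
The mapping $f^{2q-(s-a)}$ sends $\partial Q_a$ to $p_s$, and its image contains $H_s$. Hence $g^{2q}$ covers $\overline{Q_a}$ twice, and $g$ has a horseshoe.

If $a=0$, then $\kappa_1\ge A/C$. In place of a flow, take a piecewise monotone $\psi_0$ of bounded rescaled $\mathcal C^k$ norm. Choose it to be the identity on $N_0$ and near $\partial V_0$, and to map two disjoint subintervals of $H_0$ onto $H_0$. Lemma~\ref{lem:cost}(2) still applies. Since $f(H_1)=H_0$ and $f^{2q-1}(H_0)=H_1$, the mapping $g^{2q}$ covers $H_1$ twice.
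\end{proof}

\subsection{Solenoids with bounded weight}

\begin{prop}\label{prop:II}
If $k=2$, then $S$ is unstable in case \textup{(II)} as well.
\end{prop}

\begin{proof}
We work along the sequence of levels in (II), and pass to subsequences freely. Put $\lambda_i=|J^i_n|^2/|J^{i+1}_n|$, so that $\sum_i\lambda_i\le C$. The set $S$ is a Cantor set, $f(S)=S$, and each of the $b$ turning points in $S$ is a fold.

\smallskip
\noindent\emph{The limit.} Identify each $\overline{J^i_n}$ affinely with $[0,1]$, sending the inner endpoint to $0$. Then $f$ induces mappings $f_i\colon[0,1]\to[0,1]$ with $f_i(0)=0$. We have $f_i(1)=0$ at the folds, and $f_i(1)=1$ elsewhere. Moreover $|f_i''|\le C\lambda_i$ and $\osc f_i''=o(\lambda_i)$, uniformly in $i$. So $f_i$ is within $o(\lambda_i)$ in $\mathcal C^2$ of a polynomial $R_i$ of degree at most two with the same boundary values.

Write the return mapping to the interval around one of the folds as
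\[
\mathcal F_n=\phi_{n,b}\circ h_{n,b}\circ\dots\circ\phi_{n,1}\circ h_{n,1}.
\]
Here the $h_{n,l}$ are the $f_i$ at the folds, and the $\phi_{n,l}$ are the compositions in between. We may assume that $h_{n,l}\to h_l=a_lx(1-x)$ in $\mathcal C^2$.

Away from the folds, $|f_i'|\le1+C\lambda_i$ on $[0,1]$, and $|R_i'|\le1+C\lambda_i$ on the complex disc $|z|\le2$. The products of these bounds are bounded. So $\phi_{n,l}$ is bounded in $\mathcal C^2$, and is uniformly within $o(1)$ of the corresponding composition of the $R_i$. That composition is bounded on a fixed complex neighbourhood of $[0,1]$. By Montel's theorem, we may assume that $\phi_{n,l}$ converges in $\mathcal C^1$ to an analytic mapping $\phi_l$.

We have $\phi_l'>0$ on $(0,1)$. Indeed, all but boundedly many factors satisfy $|f_i''|\le1/2$, and compositions of these have derivative bounded below. Each remaining factor converges to an increasing homeomorphism of $[0,1]$ of degree at most two, which has no critical point in $(0,1)$.

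Put $F_l=\phi_l\circ h_l$ and $\mathcal F=F_b\circ\dots\circ F_1$. Each $\mathcal F_n$ has type $2^\infty$, so by Theorem~\ref{thm:open} so does $\mathcal F$. In particular $a_l>0$. Hence $\lambda_i$ is bounded below at the folds.

\smallskip
\noindent\emph{Trapping intervals.} Consider the rescaled hull $B^i_n$ at a fold. The return mapping is bounded in $\mathcal C^2$, and permutes cyclically the four hulls of level $n+2$ in $B^i_n$, mapping each onto the next. So their lengths are comparable. If $\ell$ is the length of the one containing the turning point, then $\ell\le C\ell^2$. So all four lengths are bounded below.

Let $B_l$ be the limit of the rescaled hulls at the $l$-th fold. It contains $1/2$, and $F_l(B_l)\subset B_{l+1}$. By \eqref{eq:ends}, its endpoints enter its interior within two returns. Thus $B_l\subset(0,1)$, and the second return maps a neighbourhood of $B_l$ into $B_l$. Lemma~\ref{lem:trap} gives compact intervals $L_l\subset(0,1)$ with $1/2\in\inter L_l$ and $F_l(L_l)\subset\inter L_{l+1}$.

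The only critical point of $F_l$ in $L_l$ is $1/2$, and it is non-degenerate. Orbits of $\mathcal F$ which avoid the $L_l$ pass only through the monotone end pieces, so they have bounded periods, as in Lemma~\ref{lem:gap}. Hence $\mathcal F|L_1$ has type $2^\infty$. By Theorem~\ref{thm:MMS} and analyticity, it has finitely many parabolic cycles.

\smallskip
\noindent\emph{The perturbation.} Let $\eta>0$. Proposition~\ref{prop:local} gives $G_l$ close to $F_l$ on $L_l$, whose composition has finite type, or positive entropy, as we choose. We take them so close that $\phi_l^{-1}\circ G_l-h_l$ extends to a function $v_l$, compactly supported in $(0,1)$, with $\|v_l\|_{\mathcal C^2}\le\eta$.

Let $g_n$ be obtained from $f$ by replacing each $h_{n,l}$ with $h_{n,l}+v_l$. For small $\eta$ this is again a concave unimodal self-mapping of $[0,1]$, with turning point in $L_l$. Since $\lambda_i$ is bounded below at the folds, $\|g_n-f\|_{\mathcal C^2}\le C\eta$.

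As $n\to\infty$, we have $\phi_{n,l}\circ(h_{n,l}+v_l)\to G_l$ in $\mathcal C^1(L_l)$. By Theorem~\ref{thm:open}, for large $n$ the return mapping of $g_n$ to $L_1$ has the chosen property. In the case of finite type, apply Lemma~\ref{lem:gap} to the cycle formed by the $L_l$ and their intermediate images. This bounds the periods of $g_n$ in $\bigcup_iJ^i_{n_0}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{A} and \ref{B}}
Suppose that every solenoid is unstable. The mapping $g^+$ of any one solenoid has positive entropy. The sets $\bigcup_iJ^i_{n_0}$ of different solenoids are disjoint, so we can carry out all the perturbations $g^-$ at once. A periodic orbit of the resulting mapping either lies in one of these sets, or is an orbit of $f$ which avoids them. By Lemma~\ref{lem:J}, the mapping has finite type. So it is enough to show that every solenoid is unstable.

\begin{proof}[Proof of Theorem~\ref{A}]
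For $k=2$ this follows from Corollary~\ref{cor:alt} and Propositions~\ref{prop:I} and \ref{prop:II}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If $f$ is $\mathcal C^\infty$, the perturbations below are $\mathcal C^\infty$. So it suffices to make them small in $\mathcal C^k$ for each finite $k\ge3$.

If $S$ contains a flat critical point, then case (II) of Corollary~\ref{cor:alt} is excluded, and Proposition~\ref{prop:I} applies.

Otherwise all critical points in $S$ have even order. Apply Theorem~\ref{thm:MMS} to a mapping which agrees with $f$ near $S$ and has only critical points of even order. For large $n$, the set $\bigcup_iJ^i_n$ then contains no parabolic cycle, and no critical point outside $S$. By \eqref{eq:ends} and Lemma~\ref{lem:trap}, the hulls $B^i_n$ have compact interval neighbourhoods $L_i\subset J^i_n$ with $f(L_i)\subset\inter L_{i+1}$.

Apply Proposition~\ref{prop:local} to the mappings $f|L_i$. Extend the resulting perturbations to $\mathcal C^k$-small ones with compact support in $\bigcup_iJ^i_n$. They have no turning points in $\bigcup_i(J^i_n\setminus L_i)$, so Lemma~\ref{lem:gap} shows that $S$ is unstable.
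\end{proof}

\begin{thebibliography}{dFdMP}

\bibitem[BH]{BH} L. Block and D. Hart, \emph{The bifurcation of periodic orbits of one-dimensional maps}, Ergodic Theory Dynam. Systems \textbf{2} (1982).

\bibitem[BF]{BF} R. Bowen and J. Franks, \emph{The periodic points of maps of the disk and the interval}, Topology \textbf{15} (1976).

\bibitem[CMMT]{CMMT} V.V.M.S. Chandramouli, M. Martens, W. de Melo and C. Tresser, \emph{Chaotic period doubling}, Ergodic Theory Dynam. Systems \textbf{29} (2009).

\bibitem[CT]{CT} T. Clark and S. Trejo, \emph{The boundary of chaos for interval mappings}, Proc. London Math. Soc. \textbf{121} (2020); arXiv:1903.06556.

\bibitem[Da]{Da} A. M. Davie, \emph{Period doubling for $C^{2+\epsilon}$ mappings}, Comm. Math. Phys. \textbf{176} (1996).

\bibitem[dFdMP]{dFdMP} E. de Faria, W. de Melo and A. Pinto, \emph{Global hyperbolicity of renormalization for $C^r$ unimodal mappings}, Ann. of Math. \textbf{164} (2006).

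\bibitem[HT]{HT} J. Hu and C. Tresser, \emph{Period doubling, entropy, and renormalization}, Fund. Math. \textbf{155} (1998).

\bibitem[J]{J} V. Jim\'enez L\'opez, \emph{Period doubling is the boundary of chaos and of order in the $C^1$-topology of interval maps}, Nonlinearity \textbf{15} (2002).

\bibitem[JS]{JS} V. Jim\'enez L\'opez and L. Snoha, \emph{All maps of type $2^\infty$ are boundary maps}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem[Kl]{Kl} P. Kloeden, \emph{Chaotic difference equations are dense}, Bull. Austral. Math. Soc. \textbf{15} (1976).

\bibitem[Ly]{Ly} M. Lyubich, \emph{Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture}, Ann. of Math. \textbf{149} (1999).

\bibitem[MMS]{MMS} M. Martens, W. de Melo and S. van Strien, \emph{Julia--Fatou--Sullivan theory for real one-dimensional dynamics}, Acta Math. \textbf{168} (1992).

\bibitem[dMvS]{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

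\bibitem[Mi]{Mi} M. Misiurewicz, \emph{Horseshoes for mappings of the interval}, Bull. Acad. Polon. Sci. \textbf{27} (1979).

\bibitem[Pu]{Pu} C. Pugh, \emph{The closing lemma}, Amer. J. Math. \textbf{89} (1967).

\bibitem[Sh]{Sh} W. Shen, \emph{On the metric properties of multimodal interval maps and $C^2$ density of Axiom A}, Invent. Math. \textbf{156} (2004).

\bibitem[Sm]{Sm} D. Smania, \emph{Phase space universality for multimodal maps}, Bull. Braz. Math. Soc. \textbf{36} (2005).

\bibitem[Su]{Su} D. Sullivan, \emph{Bounds, quadratic differentials, and renormalization conjectures}, AMS Centennial Publications II, 1992.

\end{thebibliography}

\end{document}
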